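\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{{\mathbb R^d}}
\newcommand{\rd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dist}{dist}

\title[Heat kernel estimates for nonlinear jump equations]
{Heat kernel estimates for nonlinear and degenerate anisotropic jump equations}
\author{Claude}
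\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp two-sided bounds for non-negative solutions of
$\partial_tv=\int F(t,x,x+z)\,\nu(\rd z)$, where $\nu$ is any non-degenerate
symmetric $\alpha$-homogeneous measure and $F$ is an antisymmetric flux subject
only to size conditions of degree one in $v$. The flux may be nonlinear and
non-monotone, and it may vanish doubly exponentially for small relative
increments of $v$. Every solution is comparable to the convolution of its
initial trace with an explicit kernel built from at most $d$ jumps. For
$\alpha<2$ this kernel is comparable to the stable density.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Consider a symmetric Markov process in $\Rd$ with jump measure
$k(x,y)\nu(\rd y-x)$, where $\nu$ is a symmetric $\alpha$-stable L\'evy measure
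and $k$ lies between two positive constants. Its density $v(t,\cdot)$ obeys the
conservation law
\begin{equation}\label{e:eq}
\partial_tv(t,x)=\mathrm{p.v.}\int_\Rd F(t,x,x+z)\,\nu(\rd z),
\end{equation}
in which $F(t,x,y)=k(x,y)(v(t,y)-v(t,x))$ is the net flux from $y$ to $x$. Heat
kernel estimates describe where the mass goes. Since Aronson's work on diffusions
\cite{Ar68}, one expects that, up to constants, the answer does not depend on the
coefficient.

\medskip

This was confirmed for isotropic $\nu$ in \cite{CK03}, and for $\nu$ carried by
the coordinate axes in \cite{Xu13,KKK19}. Kang \cite[Theorem 1.1]{Ka21} treated
$\nu(\rd z)=\1_\cV(z)|z|^{-d-\alpha}\rd z$, where $d\ge2$ and $\cV$ is a finite
union of symmetric circular cones. He showed that the heat kernel is comparable to
\begin{equation}\label{e:cone}
t^{-d/\alpha}\Big(1\wedge\frac t{|x-y|^\alpha}\Big)^{1+d/\alpha}
\Big(1\wedge\frac t{\dist(x-y,\cV)^\alpha}\Big).
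\end{equation}
Kassmann, Kim and Kumagai \cite{KKK19} conjectured that the heat kernel is
comparable to the stable density for every non-degenerate $\nu$. The decay of
that density depends delicately on the direction, see \cite{Hi94,Wa07}. For
linear kinetic equations, upper bounds based on convolution powers of the
large-jump measure appear in \cite{AN26}.

\medskip

The proofs of the anisotropic estimates rely on linearity, through the Markov
property, duality or Duhamel's formula. On the nonlinear side, the basic
equation with the same scaling is the nonlocal Trudinger equation
\begin{equation}\label{e:trud}
\partial_tu^{p-1}(x)=\mathrm{p.v.}\int k(t,x,y)\,|u(y)-u(x)|^{p-2}
\big(u(y)-u(x)\big)\,\nu(\rd y-x).
\end{equation}
For kernels comparable to the isotropic one, local boundedness and Harnack
inequalities for \eqref{e:trud} are established in \cite{BGK20,CN26,CDS26}.

\medskip

Here we ask which features of \eqref{e:eq} are responsible for the heat kernel
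bounds. In the spirit of Aronson and Serrin \cite{AS67}, we impose only
inequalities on the flux. We show that three features suffice: mass is
conserved, it flows from higher to lower density, and the flux has the linear
order of magnitude when the two densities differ by a fixed factor. When they
are close, a very weak lower bound is enough. No restriction is put on the set
of directions. The resulting bounds are those of the linear equation, although
superposition, comparison and uniform ellipticity are all unavailable.

\subsection{Setup and main result}
Let $d\ge1$ and $\alpha>0$. Let $\sigma$ be a finite symmetric measure on the
unit sphere whose support spans $\Rd$, and put
\[
\nu(A)=\int\!\!\int_0^\infty\1_A(r\theta)\frac{\rd r}{r^{1+\alpha}}\,\sigma(\rd\theta),
\qquad J(\rd x,\rd y)=\nu(\rd y-x)\,\rd x .
\]
The measure $J$ is symmetric. Let $\nu_1$ be the restriction of $\nu$ to
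$\{|z|>1\}$ and let $\varrho(x)=e^{-|x|}$. Our reference kernel is
\begin{equation}\label{e:H}
H=\sum_{k=0}^d\nu_1^{*k}*\varrho,\qquad H_t(x)=t^{-d/\alpha}H(t^{-1/\alpha}x),
\end{equation}
where $\nu_1^{*0}=\delta_0$.

Fix $p>1\vee\alpha$, $\kappa\ge1$ and a non-decreasing function
$g:(0,1]\to(0,1]$ with
\begin{equation}\label{e:loglog}
\int_0^1\log\log\frac e{g(\omega)}\,\rd\omega<\infty .
\end{equation}
We consider Borel functions $v(t,x)\ge0$ and $F(t,x,y)=-F(t,y,x)$ such that
$F(t,x,y)=0$ if $v(t,x)=v(t,y)$, and
\begin{equation}\label{e:F}
g(\omega)\,v(t,y)\le F(t,x,y)\le\kappa\,\omega^{p-1}v(t,y)
\quad\text{if }v(t,x)<v(t,y),\quad\omega=1-\frac{v(t,x)}{v(t,y)} .
\end{equation}
Apart from this, $F$ may depend on $v$ in any way. Throughout we write
$u=v^{1/(p-1)}$. Then $|F|\le C|u(y)-u(x)|^{p-1}$. Distinguishing whether
$|x-y|\le\eps|u(y)-u(x)|$ or not, we get
\begin{equation}\label{e:young}
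|F|\,|x-y|\le\eps|F|\,|u(y)-u(x)|+C\eps^{1-p}|x-y|^p,\qquad\eps>0 .
\end{equation}

As is customary for degenerate conservation laws, solutions are defined by
entropy inequalities.

\begin{definition}\label{d:sol}
Let $v$ and $F$ be as above. We call $v$ a \emph{solution} on an open time
interval if the following hold for every compact subinterval $I$.
\begin{itemize}
\item[(a)] $v$ is bounded on $I\times\Rd$, and $t\mapsto v(t)$ is weak-$*$
continuous in $L^\infty$.
\item[(b)] $|F|\,|u(y)-u(x)|$ is $\rd t\,\rd J$-integrable on
$I\times B\times\Rd$ for every ball $B$.
\item[(c)] Let $f:[0,\infty)\to\R$ be non-decreasing and Lipschitz, let
$\Psi'(s)=f(s^{1/(p-1)})$, and let $0\le\varphi\in\mathrm{Lip}_c(\Rd)$. Then for
all $t_1<t_2$ in $I$ outside a null set,
\begin{equation}\label{e:ent}
\Big[\int\Psi(v)\varphi\,\rd x\Big]_{t_1}^{t_2}
+\frac12\int_{t_1}^{t_2}\!\!\iint F\,
\big(f(u(y))\varphi(y)-f(u(x))\varphi(x)\big)\,\rd J\,\rd t\le0 .
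\end{equation}
\end{itemize}
\end{definition}

The integral converges by (b), \eqref{e:young} and $p>\alpha$. Inequality
\eqref{e:ent} is what testing \eqref{e:eq} with $f(u)\varphi$ produces. The
choices $f=\pm1$ give the weak form of \eqref{e:eq}: for all $t_1<t_2$ and
$\varphi\in\mathrm{Lip}_c(\Rd)$,
\begin{equation}\label{e:weak}
\Big[\int v\varphi\,\rd x\Big]_{t_1}^{t_2}
=-\frac12\int_{t_1}^{t_2}\!\!\iint F\,\big(\varphi(y)-\varphi(x)\big)\,\rd J\,\rd t .
\end{equation}

\begin{theorem}\label{t:main}
There is $C\ge1$, depending only on $d,\alpha,\sigma,p,\kappa,g$, with the
following property. If $v$ is a solution on $(0,T)$, $T\le\infty$, then
$v(s,x)\rd x$ converges vaguely to a Radon measure $\mu$ as $s\downarrow0$, and
for every $t\in(0,T)$ and almost every $x$,
\begin{equation}\label{e:main}
C^{-1}\int H_t(x-y)\,\mu(\rd y)\le v(t,x)\le C\int H_t(x-y)\,\mu(\rd y).
\end{equation}
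\end{theorem}

We call $\mu$ the initial trace of $v$. Solutions exist without any monotonicity
of the flux.

\begin{theorem}\label{t:ex}
Let $\Phi(t,x,y,a,b)=-\Phi(t,y,x,b,a)$ be Borel, and continuous in
$(a,b)\in[0,\infty)^2$. Assume that
\[
g(1-a/b)\,b\le\Phi(t,x,y,a,b)\le\kappa(1-a/b)^{p-1}b\qquad\text{for }a<b .
\]
Then every finite measure $\mu\ge0$ is the initial trace of a solution on
$(0,\infty)$ with flux $F=\Phi(t,x,y,v(t,x),v(t,y))$.
\end{theorem}

Thus each such equation has a heat kernel with pole $y$, that is, a solution
with trace $\delta_y$, and every such heat kernel is comparable to $H_t(x-y)$.

\begin{remark}
Let $k(t,x,y)$ be measurable, symmetric in $(x,y)$ and bounded between positive
constants. The theorems cover the following fluxes, written for $a<b$ and
$\omega=1-a/b$.
\begin{itemize}
\item[(i)] $\Phi=k\,(b^{1/(q-1)}-a^{1/(q-1)})^{q-1}$. For $q=p$ this is
\eqref{e:trud}, in the full range $1<p<\infty$, $0<\alpha<p$. The exponent
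$q=q(t,x,y)\ge p$ may also be any bounded symmetric measurable function, with
no restriction on its oscillation.
\item[(ii)] $\Phi=k\,(b-a)\exp(-\exp(\omega^{-1/2}))$, which vanishes to infinite
order at $a=b$.
\item[(iii)] Either of these multiplied by any continuous function of $(a,b)$
with values in $[1,2]$.
\end{itemize}
\end{remark}

Applied to a linear flux, Theorem \ref{t:main} identifies $H_t$ and gives the
assertion conjectured in \cite{KKK19}.

\begin{corollary}\label{c:lin}
Let $\alpha<2$ and $\kappa^{-1}\le k(x,y)=k(y,x)\le\kappa$. The Dirichlet form
$\frac12\iint(f(y)-f(x))^2k\,\rd J$, on its maximal domain in $L^2(\Rd)$, has a
heat kernel comparable to $H_t(x-y)$. In particular, $H_t$ is comparable to the
density at time $t$ of the stable process with L\'evy measure $\nu$.
\end{corollary}

\begin{corollary}\label{c:nonlin}
\begin{itemize}
\item[(i)] Two solutions with the same $\nu$ and the same initial trace are
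comparable at every time, whatever their fluxes.
\item[(ii)] Every solution on $(0,T)$ satisfies $v(t,x)\le Cv(s,y)$ for
$s/t\in[1/2,2]$ and almost all $x,y$ with $|x-y|\le t^{1/\alpha}$.
\item[(iii)] If $\alpha<2$ and $\nu$ is the cone measure of \cite{Ka21}, then
every solution with trace $\delta_y$ is comparable to \eqref{e:cone}.
\end{itemize}
\end{corollary}

We do not know whether \eqref{e:loglog} is necessary, and we claim no
uniqueness in Theorem \ref{t:ex}. Fluxes whose degree in $v$ is not one, such as
that of the porous medium equation, scale differently and are not covered.

\medskip

The proof compares $v$ with the weight $H$ directly. Section \ref{s:aux} shows
that one more jump changes $H$ by at most a constant factor, using the
elimination step from Carath\'eodory's theorem on convex cones. It also contains
a De Giorgi lemma which counts pairs of points instead of using a Sobolev
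inequality. Section \ref{s:up} proves that $H*v(t)$ is conserved up to constants
and dominates $v$. Section \ref{s:low} derives the lower bound from the upper
bound and ends with the proofs of Theorem \ref{t:main} and the corollaries.
Theorem \ref{t:ex} is proved in Section \ref{s:ex}.

Several ideas are borrowed. The choice of levels in the iteration follows
Domar's proof of Levinson's $\log\log$ theorem \cite{Do58}; for De Giorgi's
method in an infinitely degenerate setting see \cite{KRSS21}. The interaction
between low and high level sets is exploited as in \cite{CCV11}. Weighted mass
estimates for nonlinear nonlocal diffusion appear in \cite{BV14}.

\subsection*{Notation}
Constants $c,C$ depend on $d,\alpha,\sigma,p,\kappa,g$ and on parameters named
in the statement at hand, and $f_1\asymp f_2$ means $cf_2\le f_1\le Cf_2$.
Lebesgue measure is denoted by $|\cdot|$, and convolutions act on the space
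variable. Pointwise statements about $v$ hold almost everywhere. By weak
continuity, a bound valid on a cylinder also holds at each fixed time, including
the final one. The class of solutions is invariant under translations and under
$v\mapsto\ell\,v(r^\alpha t,rx)$ for $\ell,r>0$.

\section{Auxiliary results}\label{s:aux}

For $r>0$, let $\pi_r$ be the restriction of $r^\alpha\nu$ to $\{r<|z|\le2r\}$.
It is the image of $\pi_1$ under dilation by $r$.

\begin{lemma}\label{l:spread}
There is $N\in\mathbb N$ such that $\pi_r^{*N}\ge cr^{-d}\1_{B(0,r)}\rd x$ for all
$r>0$. Consequently $\nu_1^{*N}\ge c(1+|x|)^{-d-\alpha N}\rd x$.
\end{lemma}

\begin{proof}
The linearly independent tuples $(\theta_1,\dots,\theta_d)$ have positive
$\sigma^{\otimes d}$-measure, and for each of them
$(r_i)\mapsto\sum r_i\theta_i$ is a linear isomorphism. Hence
$\pi_1^{*d}\ge f\,\rd x$ for an even function $0\le f\le1$ with $\int f>0$. The
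continuous function $f*f$ is positive at $0$, so one of its convolution powers
is bounded below on $B(0,1)$. Scaling gives the first claim. The second follows
from $\nu_1\ge r^{-\alpha}\pi_r$ for $r=1,2,4,\dots$.
\end{proof}

This $N$ is fixed from now on.

\begin{lemma}\label{l:cut}
Let $\cA\subset\{(x,y):|x-y|<r\}$ and $\cP\subset\Rd\times\Rd$ be Borel sets.
Suppose that every chain $x_0,\dots,x_N$ with $(x_0,x_N)\in\cA$ and
$r<|x_i-x_{i-1}|\le2r$ has a step $(x_{i-1},x_i)\in\cP$. Then
$|\cA|\le Cr^{d+\alpha}J(\cP)$.
\end{lemma}

\begin{proof}
Integrate $\1_\cA(x_0,x_N)\le\sum_i\1_\cP(x_{i-1},x_i)$, using Lebesgue measure
for $x_0$ and $\pi_r$ for each increment. The left side gives at least
$cr^{-d}|\cA|$. By translation invariance, each term on the right gives at most
$\pi_1(\Rd)^{N-1}r^\alpha J(\cP)$.
\end{proof}

The kernel $H$ is even, bounded and integrable, and $H(x+y)\le e^{|y|}H(x)$.

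\begin{proposition}\label{p:H}
\begin{itemize}
\item[(i)] $\nu_1*H\le C_0H$ for a constant $C_0\ge1\vee\nu_1(\Rd)$.
\item[(ii)] $H_s\asymp H_t$ if $s/t\in[1/2,2]$, and $H_s*H\le CH$ if $s\le1$.
\item[(iii)] $H\le C\sum_{k=0}^{d+N}\nu_1^{*k}*\1_{B(0,1)}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We have to bound $\nu_1^{*(d+1)}*\varrho$. The measure $\nu_1$ is the image
of $\frac12\sigma(\rd\theta)\1_{\{|r|>1\}}|r|^{-1-\alpha}\rd r$ under
$(\theta,r)\mapsto r\theta$. Fix $\theta_0,\dots,\theta_d$ and a non-trivial
relation $\sum\gamma_i\theta_i=0$. The set where all $|r_i|>1$ is covered by its
subsets $D_j$ on which $|\gamma_j/r_j|=\max_i|\gamma_i/r_i|$, with
$\gamma_j\ne0$. On $D_j$ put
\[
r_i'=r_i-r_j\gamma_i/\gamma_j,\qquad i\ne j .
\]
Then $\sum_{i\ne j}r_i'\theta_i=\sum_ir_i\theta_i$ and $1\vee|r_i'|\le2|r_i|$.
For fixed $r_j$ this change of variables is a translation. Therefore
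\[
\int_{D_j}\varrho\Big(x-\sum_ir_i\theta_i\Big)\prod_i\frac{\rd r_i}{|r_i|^{1+\alpha}}
\le C\int_\Rd\varrho\Big(x-\sum_{i\ne j}r_i'\theta_i\Big)
\prod_{i\ne j}\frac{\rd r_i'}{(1\vee|r_i'|)^{1+\alpha}},
\]
with $C$ independent of the directions. Sum over $j$ and integrate over the
directions. We obtain
$\nu_1^{*(d+1)}*\varrho\le C(\nu_1+\vartheta)^{*d}*\varrho$, where $\vartheta$
is a finite measure on the closed unit ball. Since
$\vartheta*\varrho\le C\varrho$, the right side is at most $CH$.

(ii) By (i) and Lemma \ref{l:spread},
$H\ge c\,\nu_1^{*N}*\varrho\ge c(1+|x|)^{-d-\alpha N}$. Write
$H_s=\sum_{k\le d}\nu_s^{*k}*\varrho_s$, where
$\varrho_s(x)=s^{-d/\alpha}\varrho(s^{-1/\alpha}x)$ and $\nu_s$ is the
restriction of $s\nu$ to $\{|z|>s^{1/\alpha}\}$. The total mass of $\nu_s$ does
not depend on $s$, and for $s\le2$ its part outside the closed unit ball is at
most $2\nu_1$. Hence $\nu_s*H\le CH$ for $s\le2$.

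If $s\in[1/2,2]$, then $\varrho_s\le CH$, so $H_s\le CH$. Scaling gives the
first claim. If $s\le2^{-\alpha}$, then
$\varrho_s*H\le H\int\varrho(y)e^{|y|/2}\rd y$, so $H_s*H\le CH$. The first
claim extends this to $s\le1$.

(iii) Lemma \ref{l:spread} gives $\varrho\le C\nu_1^{*N}*\1_{B(0,1)}$.
\end{proof}

We call $h:\Rd\to[0,\infty)$ \emph{admissible} if $h(x+y)\le e^{|y|}h(x)$ and
$\nu_1*h\le C_0h$. For bounded $f\ge0$ and a constant $\lambda\ge0$, the
function $H*f+\lambda$ is admissible.

\medskip

We turn to solutions. Write $s_\pm=(\pm s)\vee0$.

\begin{lemma}\label{l:energy}
Let $v$ be a solution, $k\ge0$, $w=(u-k)_\pm$ and
\[
\Psi(v)=(p-1)\Big|\int_k^u(r-k)_\pm\,r^{p-2}\rd r\Big| .
\]
Let $\eta:\Rd\to[0,1]$ be $L$-Lipschitz with compact support. Then, for
$t_1<t_2$ outside a null set,
\begin{multline*}
\Big[\int\Psi(v)\eta^p\,\rd x\Big]_{t_1}^{t_2}
+\frac12\int_{t_1}^{t_2}\!\!\iint|F|\,(w(x)-w(y))_+\,\eta(x)^p\,\rd J\,\rd t\\
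\le C\int_{t_1}^{t_2}\!\!\int_{\{\eta>0\}}w(y)\int w(y+z)^{p-1}(1\wedge L|z|)^p\,
\nu(\rd z)\,\rd y\,\rd t .
\end{multline*}
\end{lemma}

\begin{proof}
Use \eqref{e:ent} with $f(u)=\pm w$ and $\varphi=\eta^p$. The integrand is
symmetric in $(x,y)$ and vanishes if $w(x)=w(y)$. If $s:=w(x)-w(y)>0$, it equals
\[
|F|\,s\,\eta(x)^p-|F|\,w(y)\big(\eta(y)^p-\eta(x)^p\big).
\]
The second term needs attention only if $w(y)>0$ and $\ell:=\eta(y)-\eta(x)>0$.
In that case $|F|\le Cs^{p-1}$, and the term is at most
$C_1|F|w(y)(\eta(x)^{p-1}\ell+\ell^p)$ in absolute value. If
$s\eta(x)\ge2C_1w(y)\ell$, the first summand is at most
$\frac12|F|s\eta(x)^p$. Otherwise it is at most $Cw(y)^p\ell^p$. The second
summand is at most $Cw(y)s^{p-1}\ell^p$. It remains to use
$s\vee w(y)\le w(x)$ and $\ell\le1\wedge L|x-y|$.
\end{proof}

For $\tau\in(0,1]$ and a solution on an interval containing $[t_0-\tau,t_0]$, set
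\[
Q=(t_0-\tau,t_0)\times B(x_0,3),\quad Q'=(t_0-\tau/2,t_0)\times B(x_0,1),\quad
K=1+d/\alpha .
\]
The next lemma is the only place where the integral in \eqref{e:loglog} is used.

\begin{lemma}\label{l:dg}
For every $M\ge1$ there is $\eps>0$, independent of $\tau$, such that:
\begin{itemize}
\item[(i)] if $v\le M$ and $\nu_1*v\le M$ on $Q$, and
$|\{v>1\}\cap Q|\le\eps\tau^K$, then $u\le2$ on $Q'$;
\item[(ii)] if $|\{v<1\}\cap Q|\le\eps\tau^K$, then $u\ge1/2$ on $Q'$.
\end{itemize}
\end{lemma}

\begin{proof}
Upper signs refer to (i) and lower signs to (ii). Put $a=\alpha/d$. Suppose
that $v(x)\wedge v(y)\le M$ and $|u(x)-u(y)|\ge\delta/N$, with $\delta\le1$.
Then the number $\omega$ in \eqref{e:F} is at least $c_1\delta$, where
$c_1=c_1(M)\le1$. Hence
\begin{equation}\label{e:Flow}
|F|\ge c\,\delta^{p-1}g(c_1\delta).
\end{equation}

({\it Step 1}) \emph{Choice of levels.} The function $G=\log\log(e/g)$ is
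non-increasing and integrable. So the numbers
\[
\omega_j=2^{-j}+\big|\{G>\tfrac j2\log(1+a)\}\big|,\qquad j\ge1,
\]
are summable, and $\log(1/g(\omega_j))\le(1+a)^{j/2}$ whenever $\omega_j\le1$.
Put $\delta_j=\omega_{j+j_0}/c_1$, with $j_0$ so large that
$\sum_{j\ge0}\delta_j\le1/4$. For a large constant $A$, define
\[
A_j=\frac{A\,2^{j(d+\alpha+1)}}{\delta_j^{p+2}g(c_1\delta_j)},
\qquad\text{so that}\qquad\sum_j(1+a)^{-j}\log A_j<\infty .
\]
Let $k_j=1\pm2\sum_{i<j}\delta_i$, $w_j=(u-k_j)_\pm$, $B_j=B(x_0,1+2^{-j})$,
$T_j=t_0-\frac\tau2(1+2^{-j})$, and
\[
X_j=\big|\{w_j>0\}\cap((T_j,t_0)\times B_j)\big|,\qquad Z_j=A_jX_j/\tau .
\]
Since $k_j\in[1/2,3/2]$, it suffices to show that $X_j\to0$. The sequence is
non-increasing, so we may assume that all $X_j$ are positive.

({\it Step 2}) \emph{The recursion.} Choose $\eta$ equal to $1$ on
$B_j'=B(x_0,1+3\cdot2^{-j-2})$ and to $0$ outside $B_j$, with $L=2^{j+2}$. Apply
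Lemma \ref{l:energy} to $w_j$, starting at a time $t_1\in(T_j,T_{j+1})$ with
$|\{w_j(t_1)>0\}\cap B_j|\le2^{j+3}X_j/\tau$. We have $w_j^{p-1}\le v$ in case
(i) and $w_j\le1$ in case (ii). So the initial term and the right side are at
most $C2^{j(1+\alpha)}X_j/\tau$. On the left side, $\Psi(v)\ge c\delta_j^2$
where $w_j\ge\delta_j$, and \eqref{e:Flow} applies on
\[
\cP_t=\{(x,y):x\in B_j',\ w_j(t,x)-w_j(t,y)\ge\delta_j/N\}.
\]
For large $A$ we obtain, for almost every $t\in(T_{j+1},t_0)$,
\[
|\{w_j(t)\ge\delta_j\}\cap B_j'|\le Z_j,\qquad\text{and}\qquad
\int_{T_{j+1}}^{t_0}J(\cP_s)\,\rd s\le Z_j .
\]
Define $r$ by $|B(0,r)|=2Z_j$ and suppose that
\begin{equation}\label{e:rsmall}
2Nr\le2^{-j-2}.
\end{equation}
Let $\cA_t$ consist of the pairs with $x\in B_{j+1}$, $w_j(t,x)>2\delta_j$,
$|x-y|<r$ and $w_j(t,y)<\delta_j$. Then
$|\cA_t|\ge\frac12|B(0,r)|\,|\{w_{j+1}(t)>0\}\cap B_{j+1}|$. A chain as in Lemma
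\ref{l:cut} stays in $B_j'$, and $w_j$ drops along it by more than $\delta_j$.
Thus it has a step in $\cP_t$. Applying that lemma and integrating in time,
\[
X_{j+1}\le Cr^\alpha Z_j\le C_2Z_j^{1+a},\qquad C_2\ge1 .
\]

({\it Step 3}) \emph{Convergence.} Put
$b_j=\sum_{i>j}(1+a)^{j-i}\log(C_2A_i)$ and $\eps=e^{-b_0}/A_0$. We claim that
$Z_j\le\tau^{1/a}e^{-b_j}$. For $j=0$ this follows from the hypothesis. If it
holds for $j$, then
\[
Z_j\le A_{j+1}^{-1/(1+a)}\le A^{-1/(1+a)}2^{-jd},
\]
which implies \eqref{e:rsmall} when $A$ is large. Step 2 then gives
\[
Z_{j+1}\le C_2A_{j+1}\tau^{1/a}e^{-(1+a)b_j}=\tau^{1/a}e^{-b_{j+1}} .
\]
This proves the claim, and $X_j\le Z_j\to0$.
\end{proof}

\section{Sharp upper bounds}\label{s:up}

We first bound a solution by its weighted mass.

\begin{proposition}\label{p:sup}
Let $v$ be a solution on an interval containing $[0,1]$. Then
\[
v(t,x)\le C\int_0^1(H*v(s))(x)\,\rd s\qquad\text{for }t\in[1/2,1].
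\]
\end{proposition}

\begin{proof}
For $\lambda>0$, the function $h=\lambda+\int_0^1H*v(s)\,\rd s$ is admissible,
and the essential supremum $S$ of $t^Kv(t,x)/h(x)$ over $(0,1)\times\Rd$ is
finite. Suppose $S>0$. Given $(t_0,x_0)\in(0,1]\times\Rd$, take
\[
\tau=t_0/2,\qquad\ell=2^{-p}e^{-1}St_0^{-K}h(x_0).
\]
On $Q$, both $v/\ell$ and $\nu_1*v/\ell$ are at most $M=2^{K+p}e^4C_0$. Since
$H\ge\varrho$,
\[
|\{v>\ell\}\cap Q|\le e^3h(x_0)/\ell\le C\tau^K/S .
\]
If $S$ exceeds a fixed constant, Lemma \ref{l:dg}(i) applies to $v/\ell$ and gives
\[
v(t,x)\le2^{p-1}\ell\le\tfrac12St^{-K}h(x)\qquad\text{on }Q'.
\]
Countably many of the cylinders $Q'$ cover $(0,1)\times\Rd$, so $S\le S/2$, a
contradiction. Hence $S\le C$, and we let $\lambda\to0$.
\end{proof}

\begin{lemma}\label{l:flux}
Let $h$ be admissible, and let $v$ be a solution with $v\le h$ on
$[1/2,1]\times\Rd$. For every interval $I\subset[1/2,1]$ and every $x_0$,
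\[
\int_I\int_{B(x_0,2)}\int|F(t,x,x+z)|\,(1\wedge|z|)\,\nu(\rd z)\,\rd x\,\rd t
\le C|I|^{1/p}h(x_0).
\]
\end{lemma}

\begin{proof}
If $h(x_0)=0$, then $h\equiv0$. Otherwise normalize $h(x_0)=1$. Use Lemma
\ref{l:energy} with $w=u$, $L=1$ and
$\1_{B(x_0,3)}\le\eta\le\1_{B(x_0,4)}$. It shows that $|F||u(x)-u(y)|$ has
integral at most $C$ over $t\in[1/2,1]$, $x\in B(x_0,2)$, $|x-y|\le1$. So
\eqref{e:young} with $\eps=|I|^{1/p}$ bounds the part $|z|\le1$. The part
$|z|>1$ is at most $C|I|$, since $|F|\le\kappa(h(x)+h(x+z))$.
\end{proof}

We now apply these two estimates at every small time scale. This shows that the
weighted mass changes slowly, both forward and backward in time.

\begin{proposition}\label{p:mass}
Let $v$ be a solution on $(0,T)$ and let $\beta=\frac12(1\wedge\alpha^{-1})$.
\begin{itemize}
\item[(i)] Let $\psi=H(x_0-\cdot)$ and $m(s)=\int v(s)\psi\,\rd x$. For $t\le1$
with $t<T$,
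\begin{equation}\label{e:totalflux}
\int_0^t\!\!\iint|F|\,(1\wedge|x-y|)\,\psi(x)\,\rd J\,\rd s
\le Ct^\beta\sup_{0<s\le t}m(s).
\end{equation}
\item[(ii)] $H_\tau*v(t)\asymp H_\tau*v(s)$ for all $\tau>0$ and $s,t\in(0,T)$
with $|t-s|\le\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Denote the supremum by $m^*$. By summing a geometric series, it is enough to
treat the time interval $(3t/4,t)$. Let $r=(t/2)^{1/\alpha}$ and rescale
$[t/2,t]$ to $[0,1]$. Proposition \ref{p:sup} and Lemma \ref{l:flux} give, for
every $x_1$,
\[
r^{-d}\int_{3t/4}^t\int_{B(x_1,2r)}\int_{|z|\le r}|F|\,\frac{|z|}r\,
\nu(\rd z)\,\rd x\,\rd s\le\frac Ct\int_{t/2}^t(H_{t/2}*v(s))(x_1)\,\rd s .
\]
Multiply by $r\psi(x_1)$ and integrate in $x_1$. On the left,
$\psi(x_1)\ge e^{-2}\psi(x)$. On the right, $H*H_{t/2}\le CH$. So the jumps with
$|z|\le r$ contribute at most $Crm^*$.

For the other jumps we use $|F|\le\kappa(v(x)+v(x+z))$ and the admissibility of
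$\psi$. They contribute at most
\[
Ct\Big(1+\int_r^1\rho^{-\alpha}\rd\rho\Big)m^* .
\]
Both bounds are at most $Ct^\beta m^*$.

(ii) By scaling we may take $\tau=1$. Apply (i) to $v(s+\cdot)$, for which the
supremum is finite. If $\varphi$ is $\psi$ times a $1$-Lipschitz cutoff with
values in $[0,1]$, then
\begin{equation}\label{e:dphi}
|\varphi(y)-\varphi(x)|\le C(1\wedge|x-y|)(\psi(x)+\psi(y)).
\end{equation}
Insert this in \eqref{e:weak} and let the cutoff increase to $1$. We get
\[
|m(s+t)-m(s)|\le Ct^\beta\sup_{[s,s+t]}m .
\]
Choose $t_*\le1$ with $Ct_*^\beta\le1/4$. For $t\le t_*$ it follows that
$\frac23m(s)\le m(s+t)\le\frac43m(s)$. At most $\lceil1/t_*\rceil$ such steps
prove the claim at the arbitrary point $x_0$.
\end{proof}

Combining the two propositions, every solution on an interval containing
$[0,1]$ satisfies
\begin{equation}\label{e:upper}
v(t)\le C\,H*v(1)\qquad\text{for }t\in[1/2,1].
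\end{equation}

\section{Lower bound estimates}\label{s:low}

Positivity spreads in two ways: from a set of positive measure, and along one
long jump.

\begin{lemma}\label{l:pos}
Let $\tau,\lambda\in(0,1]$ and $R\ge1$. Suppose that a solution satisfies one of
the following conditions:
\begin{itemize}
\item[(i)] $|\{v(t)\ge1\}\cap B(x_0,R)|\ge\lambda$ for almost every
$t\in(t_0-\tau,t_0)$;
\item[(ii)] $\nu_1*v\ge1$ on $Q$.
\end{itemize}
Then $v\ge c(\tau,\lambda,R)>0$ on $Q'$.
\end{lemma}

\begin{proof}
Put $r=R+3$ and $B=B(x_0,3+2Nr)$. Apply Lemma \ref{l:energy} with $w=(u-2k)_-$
and a cutoff equal to $1$ on $B$. The initial term and the right side are at
most $Ck^p$. If $u(x)\le k$ and $u(y)\ge2k$, then $w(x)-w(y)\ge k$ and
$|F|\ge g(1-2^{1-p})v(y)$. Hence, for every $k>0$,
\begin{equation}\label{e:good}
\int_{t_0-\tau}^{t_0}\iint\1_{\{x\in B,\ u(x)\le k,\ u(y)\ge2k\}}\,v(y)\,
\rd J\,\rd t\le Ck^{p-1}.
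\end{equation}
By Lemma \ref{l:dg}(ii), applied to $v/k^{p-1}$, it suffices to find
$k=k(\tau,\lambda,R)$ with $|\{u\le k\}\cap Q|\le\eps\tau^K$.

In case (ii), $\nu_1*(v\1_{\{u\ge2k\}})\ge1/2$ on $Q$ when $k$ is small. Then
\eqref{e:good} gives $|\{u\le k\}\cap Q|\le Ck^{p-1}$, as required.

In case (i), let $\theta\le1/2$ and use Lemma \ref{l:cut} with
\begin{align*}
\cA_t&=\{(x,y)\in B(x_0,3)\times B(x_0,R):u(t,x)\le\theta^N,\ u(t,y)\ge1\},\\
\cP_t&=\bigcup_{j=1}^N\{(x,y):x\in B,\ u(t,x)\le\theta^j,\ u(t,y)\ge\theta^{j-1}\}.
\end{align*}
For a chain joining a pair in $\cA_t$, the first $i\ge1$ with
$u(t,x_i)\ge\theta^{N-i}$ gives a step in $\cP_t$. By \eqref{e:good} with
$k=\theta^j$, we have $\int J(\cP_t)\,\rd t\le C\theta^{p-1}$. Thus
$\lambda|\{u\le\theta^N\}\cap Q|\le C\theta^{p-1}$, and we take $\theta$ small.
\end{proof}

The mass in a given ball may sit on a very small set, so it cannot be fed into
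Lemma \ref{l:pos} directly. We show that the balls where this can happen are
negligible.

\begin{theorem}\label{t:low}
Let $v$ be a solution on an interval containing $[0,1]$. Then
$v(1)\ge c\,H*v(1)$.
\end{theorem}

\begin{proof}
Let $h=H*v(1)$, which we may assume to be positive.

({\it Step 1}) Put $b(y)=\int_{B(y,1)}v(1,x)\,\rd x$ and
$G=\{b\ge\lambda h\}$. We have $b\le eh\1_G+\lambda h$ and $H*b\ge ch$.
Moreover $H*h\le Ch$ by Proposition \ref{p:H}(ii). Therefore we can fix a small
constant $\lambda$ such that
\begin{equation}\label{e:hG}
H*h_G\ge ch,\qquad h_G:=h\1_G .
\end{equation}

({\it Step 2}) Let $y\in G$, and let $\varphi$ be $1$-Lipschitz with
$\1_{B(y,1)}\le\varphi\le\1_{B(y,2)}$. By \eqref{e:weak}, \eqref{e:upper} and
Lemma \ref{l:flux},
\[
\int_{B(y,2)}v(t,x)\,\rd x\ge\big(\lambda-C(1-t)^{1/p}\big)h(y),
\qquad t\in[1/2,1].
\]
Fix $\tau\le1/2$ with $C\tau^{1/p}\le\lambda/2$. Since $v(t)\le Ch(y)$ on
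$B(y,2)$, we conclude that
\begin{equation}\label{e:fat}
|\{v(t)\ge ch(y)\}\cap B(y,2)|\ge c\qquad\text{for }t\in[1-\tau,1].
\end{equation}

({\it Step 3}) Let $n=d+N$ and $R=2n+3$. We claim that for $0\le k\le n$ and
every $y\in\Rd$,
\begin{equation}\label{e:ind}
v\ge c_k\,(\nu_1^{*k}*h_G)(y)\qquad\text{on }(1-2^{-k-1}\tau,1)\times B(y,R-2k).
\end{equation}
For $k=0$ only $y\in G$ matters. The claim then follows from \eqref{e:fat} and
Lemma \ref{l:pos}(i), with radius $R+2$ and centers $x_0\in B(y,R)$.

Assume \eqref{e:ind} for some $k<n$. Apply it at the points $y-z$ and integrate
against $\nu_1(\rd z)$. By Fubini's theorem,
$\nu_1*v\ge c_k(\nu_1^{*(k+1)}*h_G)(y)$ on the cylinder in \eqref{e:ind}. Lemma
\ref{l:pos}(ii), with centers $|x_0-y|\le R-2k-3$, gives the claim for $k+1$.

Finally, take \eqref{e:ind} at time $1$, average over $y\in B(x,1)$ and sum over
$k$. By Proposition \ref{p:H}(iii) and \eqref{e:hG},
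\[
v(1)\ge c\sum_{k=0}^n\nu_1^{*k}*\1_{B(0,1)}*h_G\ge c\,H*h_G\ge ch .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Rescale $[t/2,t]$ to $[0,1]$. Then \eqref{e:upper} and Theorem \ref{t:low} give
$v(t)\asymp H_{t/2}*v(t)$. By Propositions \ref{p:H}(ii) and \ref{p:mass}(ii),
\begin{equation}\label{e:st}
v(t)\asymp H_t*v(s)\qquad\text{for all }0<s<t<T .
\end{equation}
It remains to let $s\to0$. Fix $t_1<1\wedge T$. By Proposition \ref{p:mass}(ii),
\[
M:=\sup_{s\le t_1}\|H*v(s)\|_\infty<\infty .
\]
Every $\varphi\in\mathrm{Lip}_c(\Rd)$ satisfies \eqref{e:dphi} with $\psi=H$ and
a constant depending on $\varphi$. So \eqref{e:weak} and \eqref{e:totalflux} give
\begin{equation}\label{e:trace}
\Big|\int(v(s')-v(s))\varphi\,\rd x\Big|\le C_\varphi Ms^\beta,
\qquad0<s'<s\le t_1 .
\end{equation}
Hence $v(s)$ converges vaguely to a Radon measure $\mu$. No weighted mass is lost
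at infinity, because uniformly in $s\le t_1$,
\[
\int_{|y|>R+1}H(y)v(s,y)\,\rd y\le C\int_{|x|>R}H(x)\,(H*v(s))(x)\,\rd x
\le CM\int_{|x|>R}H\,\rd x .
\]
For fixed $t$ and $x$, the function $H_t(x-\cdot)$ is continuous and bounded by a
multiple of $H$. Thus $H_t*v(s)\to H_t*\mu$ pointwise, and \eqref{e:st} yields
\eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lin}]
Let $(P_t)$ be the semigroup of the form, let $0\le v_0\in L^1\cap L^\infty$, and
put $v(t)=P_tv_0$. Then \eqref{e:F} holds with $p=2$ and
$g(\omega)=\omega/\kappa$. The map $t\mapsto v(t)$ is continuously
differentiable in $L^2$ for $t>0$, and $f(v(t))\varphi$ belongs to the domain of
the form. So \eqref{e:ent} holds with equality, and Theorem \ref{t:main} gives
$P_tv_0\asymp H_t*v_0$. By the Radon--Nikodym theorem, $P_t$ has a kernel
comparable to $H_t(x-y)$. The choice $k=1$ gives the stable density.
\end{proof}

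\begin{proof}[Proof of Corollary \ref{c:nonlin}]
Part (i) is immediate from \eqref{e:main}. Part (ii) follows from
\eqref{e:main}, Proposition \ref{p:H}(ii) and $H(x+y)\le e^{|y|}H(x)$. In part
(iii), Corollary \ref{c:lin} and \cite[Theorem 1.1]{Ka21} show that $H_t(x-y)$
is comparable to \eqref{e:cone}.
\end{proof}

\section{Existence of heat kernels}\label{s:ex}

\begin{proof}[Proof of Theorem \ref{t:ex}]
Let $\chi_r$ be a standard mollifier supported in $B(0,r)$.

({\it Step 1}) \emph{Compactness.} Let $0\le v_n\le M$ on $I\times\Rd$, with $I$
compact. Let $0\le\eps_n\to0$ and
\[
F_n=\Phi(t,x,y,v_n(t,x),v_n(t,y))\,\1_{\{|x-y|>\eps_n\}} .
\]
Suppose that $(v_n,F_n)$ satisfies Definition \ref{d:sol}(b), and that it
satisfies \eqref{e:ent} and \eqref{e:weak} up to errors which, for fixed $f$ and
$\varphi$, tend to $0$ uniformly in $t_1,t_2\in I$. We show that a subsequence
converges to a solution.

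The proof of Lemma \ref{l:energy} uses only the sign and the upper bound of the
flux. With $w=u_n$, it bounds the integral of $|F_n||u_n(x)-u_n(y)|$ over
$I\times B\times\Rd$ uniformly in $n$, for every ball $B$. Optimizing
\eqref{e:young}, we get for intervals $I'\subset I$ and $\rho\le1$
\begin{equation}\label{e:ui}
\int_{I'}\int_B\int_{|z|\le\rho}|F_n|\,|z|\,\nu(\rd z)\,\rd x\,\rd t
\le C\big(|I'|\rho^{p-\alpha}\big)^{1/p}.
\end{equation}
Here and below, constants may depend on $M$, $I$ and $B$. By \eqref{e:weak} and
\eqref{e:ui}, the functions $t\mapsto\int v_n\varphi\,\rd x$ are equicontinuous
up to errors tending to $0$. So along a subsequence, $v_n(t)\to v(t)$ weak-$*$
for every $t\in I$, and $v$ is weak-$*$ continuous.

Let $\delta>0$ and $\eps_n<r\le1$. On pairs with $|x-y|>r$ and
$|v_n(x)-v_n(y)|\ge\delta/N$, we have $|F_n||u_n(x)-u_n(y)|\ge c_\delta>0$. Apply
Lemma \ref{l:cut}, taking for $\cP_t$ the set of such pairs with
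$\dist(x,B)\le2N$, and
\[
\cA_t=\{(x,y):x\in B,\ |x-y|<r,\ |v_n(t,x)-v_n(t,y)|\ge\delta\}.
\]
We obtain $\int_I|\cA_t|\,\rd t\le C_\delta r^{d+\alpha}$, and therefore
\[
\|v_n-\chi_r*v_n\|_{L^1(I\times B)}\le C\delta+C_\delta r^\alpha .
\]
Since $\chi_r*v_n$ converges boundedly for each $r$, it follows that $v_n\to v$
in $L^1_{\rm loc}$, and almost everywhere along a further subsequence.

If $E$ is a Lebesgue null set, then $J(E\times\Rd)=J(\Rd\times E)=0$. Hence
$F_n\to F=\Phi(t,x,y,v(t,x),v(t,y))$ almost everywhere for $\rd t\,\rd J$, and
Fatou's lemma gives (b) for the limit. Write the integrand in \eqref{e:ent} as
\[
F_n\big(f(u_n(y))-f(u_n(x))\big)\varphi(y)+F_nf(u_n(x))\big(\varphi(y)-\varphi(x)\big).
\]
The first term is non-negative, so Fatou's lemma applies to it. The integral of
the second converges, by \eqref{e:ui} for $|x-y|\le\rho$ and by dominated
convergence for $|x-y|>\rho$. Thus $v$ satisfies (c).

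({\it Step 2}) \emph{Bounded data.} Let $v^0\ge0$ be bounded and Borel. For
$\eps>0$, take a time step $\Delta$ with
$\theta:=\kappa\Delta\,\nu(\{|z|>\eps\})\le1$, and define
\[
v^{j+1}(x)=v^j(x)+\int_{j\Delta}^{(j+1)\Delta}\!\!\int_{|z|>\eps}
\Phi\big(t,x,x+z,v^j(x),v^j(x+z)\big)\,\nu(\rd z)\,\rd t .
\]
With $M_j=\sup v^j$, we have $v^{j+1}\ge(1-\theta)v^j\ge0$ and
$|v^{j+1}-v^j|\le\theta M_j$. Since $p>1$,
\[
M_{j+1}\le M_j\max_{0\le\omega\le1}(1-\omega+\theta\omega^{p-1})
=M_j(1+o(\theta))\qquad\text{as }\theta\to0 .
\]
Also, with $u^j=(v^j)^{1/(p-1)}$,
\[
\big|\Psi(v^{j+1})-\Psi(v^j)-f(u^j)(v^{j+1}-v^j)\big|
\le\mathrm{Lip}(f)\,|u^{j+1}-u^j|\,|v^{j+1}-v^j| ,
\]
which is $\mathrm{Lip}(f)\,o(\theta)$ as long as $M_j\le2M_0$. For fixed $\eps$
these errors are $o(\Delta)$ per step.

Consider the function equal to $v^j$ on $[j\Delta,(j+1)\Delta)$. If
$\Delta=\Delta(\eps)$ is small enough, it is bounded by $2M_0$ up to time
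$1/\eps$, and it satisfies \eqref{e:ent} and \eqref{e:weak} with errors tending
to $0$ as $\eps\to0$. Step 1 on the intervals $[0,l]$, $l\in\mathbb N$, and a
diagonal argument give a solution on $(0,\infty)$ with trace $v^0\rd x$.

({\it Step 3}) \emph{Measure data.} Let $v_n$ be a solution with trace
$(\chi_{1/n}*\mu)\,\rd x$. By Theorem \ref{t:main},
\[
v_n(t)\le Ct^{-d/\alpha}\mu(\Rd),\qquad H*v_n(t)\le C\mu(\Rd).
\]
Step 1 with $\eps_n=0$, on compact subintervals of $(0,\infty)$, gives a limit
solution $v$. Estimate \eqref{e:trace} holds uniformly in $n$, so the initial
trace of $v$ is $\mu$.
\end{proof}

\end{document}
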